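\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Free}{\mathrm{Free}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Coabelian subgroups with prescribed Dehn functions]{Coabelian subgroups of right-angled Artin groups realise prescribed Dehn functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Right-angled Artin groups, Dehn functions, Higman embeddings}
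\subjclass[2020]{20F65, (20F36, 20F05, 20F69)}

\begin{document}

\begin{abstract}
We prove a realisation theorem of Sapir--Birget--Rips type for kernels of homomorphisms from right-angled Artin groups onto $\ZZ^2$. For each integer $d\geq 4$, every sufficiently regular and quickly computable function between $n^d$ and $n^{d+1}$ is the Dehn function of a finitely presented kernel of this kind. Examples are $n^{2\pi}$, $n^5\log n$, and functions oscillating between $n^5$ and $n^6$. It follows that a real number $\alpha\geq 4$ is the growth exponent of the Dehn function of such a kernel if and only if it is the limit of a computable sequence of rationals. In particular, the exponent need not be computable.
\end{abstract}

\maketitle

\section{Introduction}

A subgroup is \emph{coabelian} if it is the kernel of a homomorphism onto some $\ZZ^r$. A coabelian subgroup of a right-angled Artin group is specified by very little data: a finite graph with a vector at each vertex. This class contains the Stallings--Bieri groups, the Bestvina--Brady groups \cite{BesBra} and all coabelian subgroups of direct products of free groups. The finiteness properties of its members can be read off from the labelled graph \cite{MMV}. Their Dehn functions are much less well understood.

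The case of Bestvina--Brady groups is settled. Dison bounded their Dehn functions by $n^4$ \cite{Dis}, and this bound is attained \cite{ABDDY}. Chang, Garc\'ia-Mej\'ia and Migliorini then showed that the only possibilities are $n$, $n^2$, $n^3$ and $n^4$ \cite{CGM}. For arbitrary finitely presented coabelian subgroups of right-angled Artin groups, an exponential upper bound follows from work of Llosa Isenrich \cite{Llo}.

For subgroups of direct products of free groups, Llosa Isenrich and Tessera obtained lower bounds $n^r$ for every $r$, which rules out a uniform polynomial bound \cite{LloTes}. A uniform bound does exist for three factors \cite{ABILM}. Among general subgroups of right-angled Artin groups, Brady and Soroko realised all integer powers of $n$ \cite{BraSor}, and among subgroups of CAT(0) groups Brady and Forester realised a dense set of exponents \cite{BraFor}. At the far end lie the theorems of Sapir, Birget and Rips \cite{SBR} and of Olshanskii \cite{Ols}. Using groups that simulate Turing machines, they realise every sufficiently regular and quickly computable function that is at least quadratic.

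This leaves a wide range of possible answers to the following question.

\begin{question}\label{qMain}
Which functions are Dehn functions of finitely presented coabelian subgroups of right-angled Artin groups?
\end{question}

We show that, above $n^4$, the quotient $\ZZ^2$ already allows the Dehn function to be prescribed by a computation.

\begin{theorem}\label{thmMain}
Let $d\geq 4$ be an integer and let $f:\NN\to\RR_{>0}$. Assume that there are $C\geq 1$ and $\eta>0$ such that
\begin{enumerate}
\item $C^{-1}(n/n')^{4+\eta}\leq f(n)/f(n')\leq C(n/n')^{d+1}$ for all $n\geq n'\geq 1$;
\item $f(n)\geq C^{-1}n^d$ for all $n\geq 1$;
\item an integer within distance $C$ of $\log_2 f(2^k)$ can be computed from $k$ in time $2^{o(k)}$.
\end{enumerate}
Then there are a right-angled Artin group $G$ and an epimorphism $\chi:G\to\ZZ^2$ whose kernel $N$ is finitely presented and satisfies $\delta_N\asymp f$.
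\end{theorem}

The group $G$ has dimension $6$, whatever the function $f$. We record three consequences. The first applies to every algebraic number $\alpha>4$, and to numbers such as $2\pi$.

\begin{corollary}\label{corPowers}
Let $\alpha>4$ be a real number whose first $j$ binary digits can be computed in time $2^{o(2^j)}$, and let $\theta$ be rational. Then $n^\alpha(\log n)^\theta$ is the Dehn function of the kernel of a homomorphism from a right-angled Artin group onto $\ZZ^2$.
\end{corollary}

The \emph{Dehn exponent} of a finitely presented group $N$ is $\lim_{n\to\infty}\log\delta_N(n)/\log n$, if this limit exists. For exponents at least $4$ we obtain a complete answer to Question \ref{qMain}.

\begin{corollary}\label{corSpectrum}
A real number $\alpha\geq 4$ is the Dehn exponent of a finitely presented coabelian subgroup of a right-angled Artin group if and only if it is the limit of a computable sequence of rational numbers. The quotient can always be taken to be $\ZZ^2$.
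\end{corollary}

\begin{corollary}\label{corOsc}
For every integer $d\geq 5$ there is a finitely presented kernel $N$ of a homomorphism from a right-angled Artin group onto $\ZZ^2$ for which $\log\delta_N(n)/\log n$ has lower limit $d$ and upper limit $d+1$.
\end{corollary}

The proof runs as follows. As in the presentation of Dicks and Leary \cite{DicLea}, a loop $\ell$ in the defining graph and a height $q\in\ZZ^2$ determine a relation $\ell(q)$ of $N$. If $\ell$ lies in the link of a generator, then $q$ can be moved cheaply in the direction of that generator. Using three directions, we trade a relation for several relations of half the height, a recursion reminiscent of the snowflake groups of Brady and Bridson \cite{BraBri}. The number of relations produced at each step is governed by an auxiliary finitely presented group $\Pi$, and a Higman embedding lets us prescribe these numbers by a computation.

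The main difficulty is that the embedding might create shortcuts. To exclude them we construct conjugation-invariant norms on $\Pi$, one for each height, which survive the embedding and bound areas in $N$ from below. Our upper bound refines the pushing arguments of \cite{Dis,ABDDY}. The loops used for the lower bound are modelled on the quartic examples of \cite{ABDDY}, and the invariant that we evaluate on them is in the spirit of Leary's branched covers \cite{Lea}.

Our argument does not reach exponents below $4$, and the groups $G$ are not products of free groups. The following questions are therefore not settled here.

\begin{question}
Which numbers in $(2,4)$ are Dehn exponents of coabelian subgroups of right-angled Artin groups?
\end{question}

\begin{question}
Can a finitely presented residually free group have an irrational Dehn exponent?
\end{question}

\section{Background}

Let $\langle X\mid R\rangle$ be a finite presentation. The \emph{area} of a word in $X$ is the least number of conjugates of elements of $R^{\pm1}$ whose product is freely equal to it; it is $\infty$ if there is no such product. The Dehn function $\delta(n)$ is the largest area of a null-homotopic word of length at most $n$. We write $f\preccurlyeq g$ if $f(n)\leq Cg(Cn)+Cn+C$ for some $C$, and $f\asymp g$ if $f\preccurlyeq g\preccurlyeq f$. We write $f\lesssim g$ if $f\leq Cg$, and $f\simeq g$ if $f\lesssim g\lesssim f$. The letter $C$ denotes a constant that may change from line to line.

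Given a simplicial graph with a group at each vertex, the \emph{graph product} is the quotient of the free product of these groups in which groups at adjacent vertices commute. A \emph{syllable} is a non-trivial element of a vertex group, and its \emph{type} is that vertex. By the normal form theorem \cite{Gre}, a non-empty product of syllables that is trivial contains two syllables of the same type $\kappa$ such that all syllables between them have types adjacent to $\kappa$.

If the vertex groups are free abelian with chosen bases, the graph product is a right-angled Artin group with these bases as its standard generators. Two geodesic words for the same element differ by commutations of neighbouring letters. We call $h$ a \emph{prefix} of $g$ if some geodesic word for $g$ begins with a word for $h$. In every square of the Cayley complex, one vertex has the other three as prefixes.

\begin{definition}
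A \emph{norm} on a group $K$ is a function $\nu:K\to[0,\infty]$ such that $\nu(1)=0$, $\nu(g^{-1})=\nu(g)=\nu(h^{-1}gh)$ and $\nu(gh)\leq\nu(g)+\nu(h)$ for all $g,h\in K$. Non-trivial elements may have norm $0$.
\end{definition}

If $\nu\leq M$ is a norm on $K$ and $K'$ is any group, we obtain a norm on $K\times K'$ by giving the value $M$ to all elements outside $K$. We call it the \emph{extension of $\nu$ by $M$}.

We will use the following theorem as a black box.

\begin{theorem}[Birget, Olshanskii, Rips and Sapir \cite{BORS}]\label{thmBORS}
Every finitely generated group with word problem in $\mathsf{NP}$ embeds in a finitely presented group with polynomially bounded Dehn function.
\end{theorem}

Finally, let $\Phi=\Free(a,b_0,b_1)$. For a binary string $e=e_1\dots e_k$ put
\[
a_e=(b_{e_1}\cdots b_{e_k})^{-1}\,a\,(b_{e_1}\cdots b_{e_k}).
\]
The elements $a_e$ belong to the standard free basis of the normal closure of $a$.

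\section{Embeddings that preserve norms}

In this section we construct the group $\Pi$. We start with two extension results. The first is a version of Slutsky's theorems on Graev metrics \cite{Slu}, and we include a short proof. Edge homomorphisms in graphs of groups are not required to be injective.

\begin{lemma}\label{lemGraev}
Consider a connected graph of groups with a norm on each vertex group. Assume that on each edge group the two pulled-back norms agree. Then the fundamental group has a norm $\nu$ that pulls back to the given norm on every vertex group, and that equals $\infty$ outside the normal closure of the vertex groups.
\end{lemma}

\begin{proof}
Let $\nu(g)$ be the infimum of the sum of the norms of $x_1,\dots,x_k$, taken over all ways of writing $g$ as a product of conjugates of elements $x_1,\dots,x_k$ of vertex groups. This is a norm. We must show that if $g$ is the image of an element $x_0$ of a vertex group, then the norm of $x_0$ is at most each such sum.

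There is a map from a sphere with $k+1$ holes to the graph of spaces, whose boundary circles are loops in vertex spaces representing $x_0,\dots,x_k$. Make it transverse to the middle slices of the edge cylinders. Their preimage is a finite union of disjoint circles. Each circle determines a conjugacy class in an edge group, up to inversion, and so has a well-defined norm.

The circles cut the surface into planar pieces whose adjacency graph is a tree. Each piece maps into a neighbourhood of a single vertex space. Hence the norm of each of its boundary circles is at most the sum of the norms of the others. Root the tree at the piece containing $x_0$. Applying these inequalities from the leaves to the root gives the assertion.
\end{proof}

If all the given norms are bounded by $M$, then $\min(\nu,M)$ still extends them. In the rest of this section we always truncate in this way.

The second result is Higman's rope trick \cite{Hig}, with control on both areas and norms.

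\begin{lemma}\label{lemHigman}
Let $K$ be a group with a finite generating set $X$. Let $W$ be a set of binary strings that is decidable in polynomial time. For $e\in W$ let $r_e$ be a word in $X$ that is trivial in $K$ and computable from $e$ in polynomial time. Then there is a finite presentation $\Pi_1=\langle X_1\mid R_1\rangle$ with $X\subset X_1$ such that
\begin{enumerate}
\item each $r_e$ has area at most $C(|e|+1)^C$ in $\Pi_1$;
\item for every norm $\nu\leq M$ on $K$ there is a norm $\nu_1\leq M$ on $\Pi_1$ that agrees with $\nu$ on all words in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since norms can be pulled back, we may assume that $K=\langle X\mid r_e,\ e\in W\rangle$. Let $J\leq\Free(X)*\Phi$ be generated by the elements $r_ea_e$ with $e\in W$. Membership in $J$ is decidable in polynomial time. Indeed, project the given word to $\Phi$, write the result in terms of the $a_e$ with $e\in W$ if this is possible, substitute $r_ea_e$ for $a_e$, and compare with the given word.

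Let $D$ be the double of $\Free(X)*\Phi$ along $J$. Moving a subword that lies in $J$ from one factor to the other does not change its length. So the normal form theorem for amalgams solves the word problem of $D$ in polynomial time. By Theorem \ref{thmBORS}, $D$ embeds in a finitely presented group $\widehat D$ with polynomially bounded Dehn function.

Let $\phi:D\to K$ be the identity on the first copy of $X$ and trivial on all other generators. Let $\Pi_1$ be the HNN extension of $K\times\widehat D$ with stable letter $s$ and relations $s^{-1}gs=\phi(g)g$ for $g\in D$. Let $R_1$ consist of the relations of $\widehat D$, the commutators of $X$ with the generators of $\widehat D$, and the relations $s^{-1}gs=\phi(g)g$ for the generators $g$ of $D$.

Let $U$ and $\overline U$ be the word $r_ea_e$ in the first and second factor of $D$. From $R_1$ we derive
\[
s^{-1}Us=r_eU,\qquad s^{-1}\overline Us=\overline U,\qquad U=\overline U,
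\]
each with area polynomial in $|e|$. Hence $r_e=1$ follows with polynomial area. This proves (1), and also shows that $R_1$ presents $\Pi_1$.

For (2), extend $\nu$ by $M$ to $K\times\widehat D$. Every non-trivial element of either associated subgroup has norm $M$, so Lemma \ref{lemGraev} applies.
\end{proof}

We now fix $f$ and $d$ as in Theorem \ref{thmMain}, and put
\[
\beta=d-1\geq 3,\qquad m=2^{\beta-1}\geq 4.
\]
For a finite or infinite word $w=w_1w_2\dots$ in the alphabet $\{2,m\}$ let $P_j(w)=\prod_{l\leq j}2w_l$. In this definition a finite word is continued by infinitely many letters $m$. If $w$ is non-empty, $w'$ denotes $w$ with its first letter removed.

\begin{lemma}\label{lemSigma}
There is an infinite word $\sigma$ with $P_k(\sigma)\simeq f(2^k)/4^k$, whose prefix $\sigma^{(k)}$ of length $k$ can be computed in time $2^{o(k)}$.
\end{lemma}

\begin{proof}
Let $h_k$ be the integer approximation to $\log_2f(2^k)-2k$ provided by hypothesis (3). By hypothesis (1),
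\[
2(k-j)-C\leq h_k-h_j\leq\beta(k-j)+C\qquad\text{for }j\leq k.
\]
Define $\sigma$ inductively. Put $E_k=\log_2P_k(\sigma)-h_k$, and let $\sigma_{k+1}=m$ if $E_k\leq0$ and $\sigma_{k+1}=2$ otherwise. The increments of $E_k$ are bounded. During a run of non-positive values $E_k$ falls by at most $C$, and during a run of positive values it rises by at most $C$. So $E_k$ is bounded.
\end{proof}

For real $t\geq 0$ define
\[
F_w(t)=\max\Big\{t,\ \max_{j\geq1}P_j(w)(2^{-j}t-1)\Big\}.
\]
This function is convex and non-decreasing, and it vanishes at $0$. It has the following properties:
\begin{align}
F_w(t)&\leq t^\beta &&\text{for integers }t\geq0,\label{eqF1}\\
F_w(s+t)&\leq w_1\big(F_{w'}(s)+F_{w'}(t)\big)&&\text{for }w\text{ non-empty},\label{eqF2}\\
F_\sigma\leq F_{\sigma^{(k)}},\qquad F_\sigma(2^{k+1})&\geq P_k(\sigma)&&\text{for }k\geq1.\label{eqF3}
\end{align}
For \eqref{eqF1}, note that the $j$-th term is positive only if $2^j<t$, and that $P_j(w)\leq2^{\beta j}$. For \eqref{eqF2}, comparing terms gives $F_w(2t)\leq2w_1F_{w'}(t)$, and we then use convexity. Property \eqref{eqF3} is immediate from the definition.

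We identify $\ZZ^2$ with
\[
\Lambda=\{(q_0,q_1,q_2)\in\ZZ^3\mid q_0+q_1+q_2=0\},
\]
read indices modulo $3$, and write $|q|=\max_i|q_i|$. The next proposition collects everything that we need to know about $\Pi$.

\begin{proposition}\label{propPi}
There are a finite presentation $\Pi=\langle Y\mid R\rangle$, a letter $x\in Y$, and a finite family of disjoint subsets $Y_v\subset Y\setminus\{x\}$, $v\in\mathcal V$, each with an index $i(v)\in\ZZ/3$, such that the following hold. A letter of $Y_v$ is also said to have index $i(v)$.
\begin{enumerate}[(a)]
\item For each $q\in\Lambda$ there is a norm $\nu_q\leq6|q|^\beta$ on $\Pi$ with $\nu_q(x)=F_\sigma(|q_0|)$. The restriction of $\nu_q$ to $\langle Y_v\rangle$ depends only on $q_{i(v)}$.
\item $\Pi$ is normally generated by a set $Z\subset\bigcup_vY_v$. Each $z\in Z$ of index $i$ is a product of $2m$ conjugates of elements of $Z$ of index different from $i$.
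\item For each $i$ there are $v_i\in\mathcal V$ of index $i$ and words $x_{w,i}$ in $Y_{v_i}$ of length at most $C(|w|+1)$, one for each finite word $w$. If $w$ is non-empty, then $x_{w,i}$ is a product of $w_1$ conjugates of $x_{w',i+1}$ and $w_1$ conjugates of $x_{w',i+2}$, by a relation of area at most $C|w|^C$.
\item For each $k\geq 1$ the letter $x$ is a product of two conjugates of $x_{\sigma^{(k)},0}$, by a relation of area $2^{o(k)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The groups below do not depend on $q$; only the norms do. Put
\[
M_q=\frac{2m}{m+1}\sum_i|q_i|^\beta,\qquad\text{so that}\qquad |q|^\beta\leq M_q\leq6|q|^\beta.
\]

\emph{Step 1: the elements $x_{w,i}$.} Identify finite words in $\{2,m\}$ with binary strings. Let $E$ be the elementary abelian $2$-group with basis $(x_w)_w$. For an integer $t\geq0$, give a product of distinct basis elements $x_w$ the norm $\max F_w(t)$. By \eqref{eqF1} we can extend this norm by $t^\beta$ to $E\times\Phi$. Let
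\[
B=\langle E\times\Phi,\ \tau\mid\tau^{-1}a_w\tau=x_wa_w\text{ for all }w\rangle.
\]
Both associated subgroups are free on the given generators and meet $E$ trivially. Lemma \ref{lemGraev} therefore yields a norm $\mu_t\leq t^\beta$ on $B$ with $\mu_t(x_w)=F_w(t)$. The group $B$ is generated by $a,b_0,b_1,\tau$, and $x_w=\tau^{-1}a_w\tau a_w^{-1}$ has length at most $C(|w|+1)$.

Let $V=B_0\times B_1\times B_2\times\langle x\mid x^2\rangle$, where $B_i$ is a copy of $B$, and let $x_{w,i}\in B_i$ be the copy of $x_w$. Give $B_i$ the norm $\mu_{|q_i|}$, give $x$ the norm $F_\sigma(|q_0|)$, and give $V$ the maximum of these four norms. It is bounded by $M_q$.

\emph{Step 2: the relations in (c) and (d).} A \emph{rule} is a tuple $(y_0,\dots,y_l)$ of involutions in $V$ of one of the forms
\[
(x_{w,i},\underbrace{x_{w',i+1},\dots,x_{w',i+1}}_{w_1},\underbrace{x_{w',i+2},\dots,x_{w',i+2}}_{w_1}),\qquad(x,\,x_{\sigma^{(k)},0},\,x_{\sigma^{(k)},0}).
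\]
In a rule, the norm of each entry is at most the sum of the norms of the others. For $y_0$ this follows from \eqref{eqF2}, \eqref{eqF3} and $|q_i|\leq|q_{i+1}|+|q_{i+2}|$. Every other entry occurs at least twice.

For each rule consider $(\ZZ/2)^{l+1}$, with basis $\bar y_0,\dots,\bar y_l$, and give it the Hamming norm in which the weight of $\bar y_j$ is the norm of $y_j$. Let $Q$ be its quotient by $\bar y_0\cdots\bar y_l$, with the quotient norm truncated at $M_q$. By the previous paragraph, $\bar y_j\in Q$ still has the same norm as $y_j$.

Join each of these groups $Q$ to $V$ by $l+1$ edges, the $j$-th of which identifies $\bar y_j$ with $y_j$. Take the edges with $j=0$ as a spanning tree. In the fundamental group each rule gives a relation
\begin{equation}\label{eqRule}
y_0=\prod_{j=1}^l\gamma_j^{-1}y_j\gamma_j,
\end{equation}
where the $\gamma_j$ are stable letters. The norms extend by Lemma \ref{lemGraev}.

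The stable letters of all the rules freely generate a subgroup whose non-trivial elements have norm $M_q$. Amalgamate along this subgroup with a new copy of $\Phi$, in which all non-trivial elements have norm $M_q$. Here each stable letter is identified with an element $a_e$, where $e$ is a binary code for $(w,i,j)$ or $(k,j)$ of length $O(|w|)$ or $O(k)$, respectively. The norm extends again. The resulting group $K$ is generated by the finite set $X$ consisting of $x$, the generators of the $B_i$, and the generators of the new copy of $\Phi$.

\emph{Step 3: a finite presentation.} Write the relations \eqref{eqRule} as words in $X$. Index those of the first kind by strings coding $(w,i)$. Index those of the second kind by strings recording, in unary, both $k$ and the running time of the computation of $\sigma^{(k)}$. The hypotheses of Lemma \ref{lemHigman} are then satisfied. We obtain a finitely presented group $\Pi_1=\langle X_1\mid R_1\rangle$, with norms bounded by $M_q$, in which (c) and (d) hold. We let $Y_{v_i}$ be the set of four generators of $B_i$.

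\emph{Step 4: a finite group.} To arrange (b) we need a group in which the analogous relations hold without new conjugating letters. Give $\mathrm{Alt}(4m)$ the norm $\|\pi\|=\frac14|\mathrm{supp}(\pi)|$. Let $\pi_1=(12)(34)$ and let $\pi_m$ be an involution without fixed points, so that $\|\pi_1\|=1$ and $\|\pi_m\|=m$. Then $\pi_m$ is a product of $m$ conjugates of $\pi_1$. Conversely, $\pi_1$ is a product of two conjugates of $\pi_m$, and hence of $m$ conjugates, because $m$ is even.

Let $H$ be the product of six copies of $\mathrm{Alt}(4m)$, indexed by the pairs $(i,j)$ of distinct elements of $\ZZ/3$. Let $z_i\in H$ have entry $\pi_m$ in the coordinates $(i,\cdot)$, entry $\pi_1$ in the coordinates $(\cdot,i)$, and trivial entries elsewhere. Checking each coordinate shows that $z_i$ is a product of $m$ conjugates of $z_{i+1}$ and $m$ conjugates of $z_{i+2}$. Since $\mathrm{Alt}(4m)$ is simple and non-abelian, the $z_i$ normally generate $H$.

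The vector with entries $c_i=2|q_i|^\beta$ satisfies $0\leq c_i\leq m(c_{i+1}+c_{i+2})$. These inequalities define the cone in $\RR^3$ spanned by the six vectors $m\mathbf e_i+\mathbf e_j$ with $i\neq j$. So we can write $c=\sum\lambda_{ij}(m\mathbf e_i+\mathbf e_j)$ with $\lambda_{ij}\geq0$. Give $H$ the norm $\sum\lambda_{ij}\|\cdot\|_{ij}$. Then $z_i$ has norm $2|q_i|^\beta$. The largest value of this norm is $m\sum\lambda_{ij}=M_q$, and it is attained at the involution $h=(\pi_m,\dots,\pi_m)$.

\emph{Step 5: normal generation.} For each $y\in X_1$ take an infinite dihedral group $\langle\iota\rangle*\langle\iota'\rangle$. Give $(\iota\iota')^k$ the norm of $y^k$, and give every reflection the norm $M_q$. This defines a norm. Attach this group to $\Pi_1$ by $\iota\iota'=y$. Then attach two new copies of $H$ to it, by $\iota=h$ and $\iota'=h$ respectively.

Let $\Pi$ be the fundamental group of the resulting finite tree of groups. It is finitely presented, and it is normally generated by the set $Z$ of all copies of the $z_i$. Choose a presentation that extends the one of $\Pi_1$ and has the elements of $Z$ among its letters. Let each copy of $z_i$ form a set $Y_v$ of its own, of index $i$. Then (b) holds.

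Lemma \ref{lemGraev} gives a norm $\nu_q\leq M_q$ on $\Pi$. Its value on $x$ is $F_\sigma(|q_0|)$, it agrees with $\mu_{|q_i|}$ on words in $Y_{v_i}$, and its value on each copy of the involution $z_i$ is $2|q_i|^\beta$. This proves (a).
\end{proof}

\section{Proof of Theorem \ref{thmMain}}

\subsection{The group}

Triangulate the presentation complex of $\Pi$ as follows. Divide each petal of the rose into four edges. In each $2$-cell insert a concentric cycle of new vertices, triangulate the annulus, and cone off the new cycle. The result is a simplicial complex $\Sigma$ in which every union of petals is a full subcomplex. Let $\xi$ be the petal of $x$. Let $\Delta$ be the graph obtained from the $1$-skeleton of $\Sigma$ by dividing every edge outside $\xi$ into three.

A \emph{cap} is either a triangle of $\Sigma$ or an element of $\mathcal V$. Each cap $c$ has a connected subgraph $\Delta_c\subset\Delta$. For a triangle this is its boundary, and for $v\in\mathcal V$ it is the union of the petals of $Y_v$. For vertices $u,u'\in\Delta_c$ fix a shortest path $p_c(u,u')$ in $\Delta_c$, in such a way that $p_c(u',u)$ is its reverse.

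\begin{lemma}\label{lemGraph}
\leavevmode
\begin{enumerate}
\item Every embedded cycle in $\Delta$ other than $\xi$ has length at least $7$.
\item If $u,u'\in\Delta_c\cap\Delta_{c'}$, then $p_c(u,u')=p_{c'}(u,u')$.
\item A reduced path of length at most $2$ in $\Delta$ with endpoints $u,u'\in\Delta_c$ is equal to $p_c(u,u')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\xi$ is full, any other embedded cycle contains at least three edges of $\Sigma$, at least two of which lie outside $\xi$. This proves (1). In particular, a reduced path of length at most $3$ in $\Delta_c$ is the unique shortest path in $\Delta_c$ between its endpoints.

By fullness, and because the sets $Y_v$ are disjoint, each of the intersections $\Delta_c\cap\xi$ and $\Delta_c\cap\Delta_{c'}$ with $c\neq c'$ is empty, a vertex of $\Sigma$ or an edge of $\Sigma$. This gives (2). If the path in (3) left $\Delta_c$, it would leave and return at vertices of $\Sigma$, and hence along edges of $\xi$. This is incompatible with the form of $\Delta_c\cap\xi$.
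\end{proof}

Let $\Gamma$ be the graph obtained from $\Delta$ by adding a vertex for each cap $c$ and joining it to all vertices of $\Delta_c$. To a vertex $\kappa$ of $\Gamma$ assign the group
\[
\Lambda_\kappa=\begin{cases}\{q\in\Lambda\mid q_{i(\kappa)}=0\}\cong\ZZ&\text{if }\kappa\in\mathcal V,\\ \Lambda\cong\ZZ^2&\text{otherwise.}\end{cases}
\]
Let $G$ be the graph product of these groups, and write $\kappa(\lambda)$ for the element $\lambda\in\Lambda_\kappa$ of the group at $\kappa$. Fix a basis of $\Lambda$ containing $\mu=(1,-1,0)$, and a generator of each $\Lambda_v$ with $v\in\mathcal V$. This makes $G$ a right-angled Artin group of dimension $6$. Define
\[
\chi:G\to\Lambda,\qquad\chi(\kappa(\lambda))=\lambda,\qquad N=\ker\chi.
\]
We call $\chi(g)$ the \emph{height} of $g$.

For $\kappa\in\Delta$ let $\Delta_\kappa$ be the union of the edges of $\Delta$ at $\kappa$. Thus $\Delta_\kappa$ is now defined for all vertices of $\Gamma$. Let $S\subset N$ be the finite set of elements $\kappa(\lambda)u(-\lambda)$, where $u\in\Delta_\kappa$ is different from $\kappa$ and $\lambda$ is a basis vector of $\Lambda_\kappa$.

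Areas of words in $S$ are taken with respect to the set of all relations of $N$ of length at most $R_0$. The constant $R_0$ is chosen so large that this set includes the finitely many relations needed below. We will see that this is a presentation of $N$. The elements of $S$ supported on a given clique of $\Gamma$ generate an abelian group, so we may assume that a relation of length $l$ among them has area $\lesssim l^2$.

\subsection{Relations associated with loops}

For $u\in\Delta_\kappa$ and $\lambda\in\Lambda_\kappa$, let $(\kappa,u)_\lambda$ be a word in $S$ of length $\lesssim|\lambda|$, supported on $\{\kappa,u\}$, that represents $\kappa(\lambda)u(-\lambda)$. For an edge $\{u,u'\}$ of $\Delta$ we take $(u',u)_\lambda=(u,u')_\lambda^{-1}$. For a path $p=(u_0,\dots,u_l)$ in $\Delta$ and $q\in\Lambda$ put
\[
p(q)=(u_0,u_1)_q\,(u_1,u_2)_q\cdots(u_{l-1},u_l)_q.
\]
This word represents $u_0(q)u_l(-q)$. If $\ell$ is a loop, then $\ell(q)$ is a relation of $N$, and we write $A(\ell,q)$ for its area. This number depends only on $q$ and on the free homotopy class of $\ell$ in $\Delta$. We regard words in $Y$ as loops in $\Delta$.

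\begin{lemma}\label{lemBand}
Let $\kappa\in\Gamma$, $\lambda\in\Lambda_\kappa$ and $q\in\Lambda$, and let $p$ be a path in $\Delta_\kappa$ from $u$ to $u'$. Then the relation
\[
p(q)\,(\kappa,u')_\lambda=(\kappa,u)_\lambda\,p(q+\lambda)
\]
has area $\lesssim|p|(|q|+|\lambda|)^2$.
\end{lemma}

\begin{proof}
If $p$ is a single edge, this relation is supported on a clique. The general case follows by concatenation.
\end{proof}

In particular, for a word $\omega$ in $Y_v$ and $\lambda\in\Lambda_v$,
\begin{equation}\label{eqSlide}
A(\omega,q)\leq A(\omega,q+\lambda)+C|\omega|(|q|+|\lambda|)^2.
\end{equation}
Taking $\kappa$ to be a triangle and $\lambda=-q$, we see that $A(\ell,q)\lesssim|q|^2$ when $\ell$ is the boundary of a triangle. The same then holds for each relator of $\Pi$. So if $\omega$ equals a product of conjugates of $\omega_1,\dots,\omega_l$ by a relation of area $t$ in $\Pi$, then
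\begin{equation}\label{eqSplit}
A(\omega,q)\leq\sum_jA(\omega_j,q)+Ct|q|^2.
\end{equation}

\begin{lemma}\label{lemCost}
For every loop $\ell$ in $\Delta$ we have $A(\ell,q)\lesssim|\ell|\,|q|^\beta$. Moreover $A(\xi,q)\lesssim f(2^k)/4^k$ whenever $|q|\leq2^k$ and $k\geq1$.
\end{lemma}

\begin{proof}
Let $\Omega_{i,k}$ be the set of $q\in\Lambda$ with $|q_i|\leq2^k$ and $|q|\leq2^{k+1}$. Given $q\in\Omega_{i,k}$ with $k\geq1$, let $q'\in\Lambda$ have $i$-th coordinate $q_i$ and other coordinates $-\lceil q_i/2\rceil$ and $-\lfloor q_i/2\rfloor$. Then $q'\in\Omega_{j,k-1}$ for both $j\neq i$, and $q'-q\in\Lambda_v$ for every $v$ of index $i$.

Let $A_k$ be the maximum of $A(z,q)$ over all $z\in Z$ and $q\in\Omega_{i,k}$, where $i$ is the index of $z$. By the choice of $R_0$ we have $A_0\leq1$. Move $q$ to $q'$ using \eqref{eqSlide}, and then apply \eqref{eqSplit} to the relation in Proposition \ref{propPi}(b). This gives
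\[
A_k\leq2^\beta A_{k-1}+C4^k.
\]
As $\beta>2$, it follows that $A(z,q)\lesssim|q|^\beta$. The finitely generated group $\pi_1(\Delta)$ is normally generated by $Z$ and the boundaries of the triangles, so the first assertion follows.

Now let $A_w$ be the maximum of $A(x_{w,i},q)$ over all $i$ and $q\in\Omega_{i,|w|}$. We may assume that $A_w\leq1$ for the empty word. The same argument with Proposition \ref{propPi}(c) gives
\[
A_w\leq2w_1A_{w'}+C|w|^C4^{|w|}.
\]
By Lemma \ref{lemSigma} and hypothesis (1), $P_j(\sigma)\lesssim2^{-(2+\eta)(k-j)}P_k(\sigma)$ for $j\leq k$. Therefore
\[
A_{\sigma^{(k)}}\lesssim\sum_{j=0}^kP_j(\sigma)\,(k-j+1)^C\,4^{k-j}\lesssim P_k(\sigma).
\]
For $|q|\leq2^k$, Proposition \ref{propPi}(d) now gives
\[
A(\xi,q)\leq2A_{\sigma^{(k)}}+2^{o(k)}4^k\lesssim P_k(\sigma)\simeq f(2^k)/4^k.\qedhere
\]
\end{proof}

\subsection{The upper bound}

A filling in $G$ of a loop of length $n$ has about $n^2$ cells. Pushing it into $N$ cell by cell would only give the bound $n^{\beta+2}=n^{d+1}$. We show that only $O(n)$ of the relations that arise require the first estimate of Lemma \ref{lemCost}.

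\begin{proposition}\label{propUpper}
The set $S$ generates $N$, and every word of length $n$ in $S$ that is trivial in $N$ has area $\lesssim f(n)$.
\end{proposition}

\begin{proof}
Let $\kappa_1(\lambda_1)\cdots\kappa_l(\lambda_l)$ be an element of $N$, and put $q^{j}=\lambda_1+\dots+\lambda_j$. Choose $u_j\in\Delta_{\kappa_j}$ and shortest paths $p_j$ in $\Delta$ from $u_j$ to $u_{j+1}$, with indices modulo $l$. Then
\begin{equation}\label{eqPush}
\kappa_1(\lambda_1)\cdots\kappa_l(\lambda_l)=\prod_{j=1}^l(\kappa_j,u_j)_{\lambda_j}\,p_j(q^{j}).
\end{equation}
So $S$ generates $N$.

Let $\omega$ be a word of length $n\geq 1$ in $S$ that is trivial in $N$, and expand it into $2n$ syllables. We draw a picture of its reduction in a disc. Start one \emph{strand} for each syllable on the boundary circle, in order. By the normal form theorem there are two syllables of the same type $\kappa$ separated only by syllables of types adjacent to $\kappa$. Move the first strand across the intermediate ones, and end both strands at a common \emph{junction}. If the product of the two syllables is non-trivial, start a new strand there, labelled by this product. Repeat until no syllable remains.

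Strands cross only if their types are adjacent in $\Gamma$. Any two strands cross at most once, because a strand ends as soon as it has been moved. Call the junctions and the endpoints on the circle \emph{nodes}. There are at most $4n$ nodes and at most $4n$ strands. So the plane graph $\mathcal P$ formed by the strands and the circle has $O(n^2)$ vertices and edges. Each face $\varphi$ of $\mathcal P$ in the disc corresponds to an element of $G$, represented by an initial segment of one of the intermediate words. Its height $q_\varphi$ satisfies $|q_\varphi|\lesssim n$. Likewise the label $\kappa(\lambda)$ of each strand satisfies $|\lambda|\lesssim n$.

Let $\mathcal P_0$ be the plane graph formed by the circle and the strands whose types lie in $\Delta$. Its vertices are the nodes on it and the crossings between two such strands. Both graphs are connected, since every strand is joined to the circle through strands of its own type. Call a face of $\mathcal P_0$ \emph{plain} if its closure contains no node.

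\begin{claim}\label{claimFaces}
Apart from a set of faces of total perimeter $O(n)$, each face of $\mathcal P$ in the disc either
\begin{enumerate}[(i)]
\item lies in a plain face of $\mathcal P_0$ with four sides, or
\item has four sides, of types $u,c,u',c'$, where $u,u'\in\Delta$ and $c,c'$ are caps.
\end{enumerate}
\end{claim}

\begin{proof}
The types of the sides of a plain face form a closed walk in $\Delta$. Its length is at least $4$, because strands do not cross themselves, two strands cross at most once, and $\Delta$ has no triangles. There are $O(n)$ faces that are not plain, and all but $O(n)$ vertices of $\mathcal P_0$ have degree $4$. Euler's formula on the sphere reads
\[
\sum_{\text{faces}}(\deg-4)+\sum_{\text{vertices}}(\deg-4)=-8.
\]
It follows that the faces of $\mathcal P_0$ other than the plain quadrilaterals have total perimeter $O(n)$.

Let $\Psi$ be one of these faces. The edges of $\mathcal P$ inside $\Psi$ lie on strands whose types are caps, and such strands do not cross each other. In total only $O(n)$ of these edges are incident to a node. The others are disjoint \emph{chords}, each joining two distinct sides of $\Psi$.

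The chords cut $\Psi$ into pieces whose adjacency graph is a tree. Call a piece \emph{marked} if it contains a corner of $\Psi$ or a node. Over all $\Psi$ there are $O(n)$ marked pieces, and every leaf is marked. In a tree, the degrees of the vertices of degree at least $3$ sum to at most three times the number of leaves. Hence the pieces that are marked or have degree at least $3$ are bordered by $O(n)$ chords in total. So the faces of $\mathcal P$ inside them have total perimeter $O(n)$. Every other piece is a face of the form (ii).
\end{proof}

We now turn $\mathcal P$ into a filling in $N$. For each vertex $\zeta$ of $\mathcal P$ choose $u_\zeta\in\Delta$ as follows. At a crossing, take the type of one of the two strands; at least one of these types lies in $\Delta$. At a node of type $\kappa$, take any vertex of $\Delta_\kappa$.

To an edge of $\mathcal P$ from $\zeta$ to $\zeta'$ assign a path $p$ from $u_\zeta$ to $u_{\zeta'}$. If the type of the edge is a cap $c$, take $p_c(u_\zeta,u_{\zeta'})$. If its type is $\kappa\in\Delta$, take the reduced path in the star $\Delta_\kappa$. If it lies on the circle, take a shortest path in $\Delta$. These paths have bounded length, and around each face $\varphi$ they form a loop $\ell_\varphi$ in $\Delta$.

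Thicken the interior vertices of $\mathcal P$ to small discs and the interior edges to bands. Consider a band from $\zeta$ to $\zeta'$ on a strand labelled $\kappa(\lambda)$, lying between faces of heights $q$ and $q+\lambda$. Label its long sides by $p(q)$ and $p(q+\lambda)$, and its short sides by $(\kappa,u_\zeta)_\lambda$ and $(\kappa,u_{\zeta'})_\lambda$. By Lemma \ref{lemBand} its boundary has area $\lesssim n^2$. The boundary of each small disc is a relation of length $\lesssim n$ supported on a clique, so it also has area $\lesssim n^2$. The boundary of a face $\varphi$ is labelled $\ell_\varphi(q_\varphi)$.

The outer boundary is labelled by the right-hand side of \eqref{eqPush}. Here $q^{j}=0$ for even $j$, and $q^{j}$ is bounded for odd $j$. So this word is obtained from $\omega$ by applying $n$ relations of bounded length. Altogether,
\[
\Area(\omega)\lesssim n^4+\sum_\varphi A(\ell_\varphi,q_\varphi).
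\]

Suppose that $\varphi$ is of the form (i). The sides of the quadrilateral containing it trace a closed walk of length $4$ in $\Delta$. By Lemma \ref{lemGraph}(1), its image $\Theta$ is either $\xi$ or a path of length at most $2$. By Lemma \ref{lemGraph}(3), the loop $\ell_\varphi$ lies in $\Theta$. It is therefore freely homotopic to a power of $\xi$, and Lemma \ref{lemCost} gives $A(\ell_\varphi,q_\varphi)\lesssim|\ell_\varphi|f(n)/n^2$. These faces contribute $\lesssim f(n)$ in total.

If $\varphi$ is of the form (ii), then $\ell_\varphi=p_c(u,u')\,p_{c'}(u',u)$. This loop is freely trivial by Lemma \ref{lemGraph}(2), so these faces contribute nothing.

By Claim \ref{claimFaces} and Lemma \ref{lemCost}, the remaining faces contribute $\lesssim n\cdot n^\beta=n^d$. Hence $\Area(\omega)\lesssim n^4+f(n)+n^d\lesssim f(n)$, by hypothesis (2).
\end{proof}

\subsection{The lower bound}

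\begin{proposition}\label{propLower}
For $n=2^k$ with $k\geq 1$, there is a null-homotopic word of length $16n$ in $S$ with area $\gtrsim f(n)$.
\end{proposition}

\begin{proof}
The flag complex of $\Gamma\setminus\mathcal V$ is a subdivision of $\Sigma$, so its fundamental group is $\Pi$. Choose a spanning tree in it that contains all but one edge of each petal. Then each pair of equal or adjacent vertices $u,u'$ of $\Gamma\setminus\mathcal V$ determines an element $[u,u']\in\Pi$. These elements have three properties:
\begin{itemize}
\item $[u,u'][u',u'']=[u,u'']$ if $u,u',u''$ lie in a clique;
\item $[u,u']\in\langle Y_v\rangle$ if $u,u'\in\Delta_v$;
\item their product around $\xi$ is conjugate to $x^{\pm1}$.
\end{itemize}

Let $T_0\leq G$ be the free group generated by the groups at the vertices of $\mathcal V$, and let $T$ be a left coset of $T_0$. It spans a tree in the Cayley graph of $G$. We make this a tree of groups. At $t\in T$ we place a copy $\Pi_t$ of $\Pi$ with the norm $\nu_{\chi(t)}$. Along an edge of type $v$ we identify the two copies of $\langle Y_v\rangle$. The heights at the ends of this edge have the same $i(v)$-th coordinate. So Proposition \ref{propPi}(a) and Lemma \ref{lemGraev} give a norm $\nu_T$ on the fundamental group $\Pi_T$ that extends all the $\nu_{\chi(t)}$.

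Next we label the edges of the Cayley graph of $G$ by elements of $\Pi_T$. Every $g\in G$ has a unique decomposition $g=th$, where $t\in T$ and no geodesic word for $h$ begins with a letter of $T_0$. If $h\neq1$, the types of the letters with which a geodesic word for $h$ can begin form a clique $I(h)$ in $\Gamma\setminus\mathcal V$. Choose $u(h)\in I(h)$.

Let $s$ be a standard generator or its inverse. There are two possibilities for the decomposition of $gs$.
\begin{itemize}
\item It is $t\cdot(hs)$. If $h$ and $hs$ are both non-trivial, we label the edge from $g$ to $gs$ by $[u(h),u(hs)]\in\Pi_t$. This makes sense because one of $h,hs$ is a prefix of the other, so that one of $I(h),I(hs)$ contains the other. If $h$ or $hs$ is trivial, the label is $1$.
\item It is $(ts)\cdot h$, where $s$ has type $v\in\mathcal V$ and all letters of $h$ have types in $\Delta_v$. In this case the label is $1$.
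\end{itemize}
For a loop $\gamma$ in the Cayley graph, let $\mathrm{hol}_T(\gamma)\in\Pi_T$ be the product of its labels.

\begin{claim}\label{claimSquare}
The boundary of a square has trivial holonomy, unless the square has a vertex $t\in T$. In that case the holonomy has norm at most $6|\chi(t)|^\beta$.
\end{claim}

\begin{proof}
Suppose that the square has an edge of the second kind. Then its vertices are $th$, $th'$, $(ts)h'$ and $(ts)h$, where $s$ has type $v\in\mathcal V$ and all letters of $h$ and $h'$ have types in $\Delta_v$. Two of its labels are $1$. The other two are the same element of $\langle Y_v\rangle$, read in $\Pi_t$ and in $\Pi_{ts}$, and they cancel.

Otherwise all four vertices have the same component $t$, and the holonomy lies in $\Pi_t$. It thus has norm at most $6|\chi(t)|^\beta$. If $t$ is not a vertex of the square, then all four components $h$ are non-trivial, and one of them has the others as prefixes. So the four vertices $u(h)$ lie in a clique, and the holonomy is trivial.
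\end{proof}

Define $\|\gamma\|=\sum_T\nu_T(\mathrm{hol}_T(\gamma))$, where the sum runs over all left cosets of $T_0$. Let $\gamma$ be the loop at the identity spelled by a word in $S$ of area $A$. The word is freely equal to a product of $A$ conjugates of relators by words in $S$. Hence $\gamma$ is freely equal to a product of at most $CA$ conjugates of boundaries of squares, all of bounded height. Each square meets at most four cosets, so Claim \ref{claimSquare} yields
\begin{equation}\label{eqNormArea}
\|\gamma\|\lesssim A.
\end{equation}

It remains to find short loops of large norm. Let $u_1,u_2,u_3,u_4$ be the vertices of $\xi$ in cyclic order, and put $s_j=u_j(\mu)$. These standard generators span a subgroup
\[
G_\xi=\langle s_1,s_3\rangle\times\langle s_2,s_4\rangle\cong F_2\times F_2.
\]
Consider the reduced words
\[
U=s_3^n(s_1s_3^{-1})^ns_3^{-n},\qquad U'=s_4^n(s_2s_4^{-1})^ns_4^{-n}.
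\]
They represent commuting elements of $N$. The same elements are represented by the following words of length $4n$ in $S$:
\begin{align*}
\widehat U&=(s_3s_2^{-1})^n\big((s_1s_2^{-1})(s_2s_3^{-1})\big)^n(s_3s_2^{-1})^{-n},\\
\widehat U'&=(s_4s_1^{-1})^n\big((s_2s_1^{-1})(s_1s_4^{-1})\big)^n(s_4s_1^{-1})^{-n}.
\end{align*}
Let $\gamma$ be the loop $\widehat U\,\widehat U'\,\widehat U^{-1}\,\widehat U'^{-1}$. For $1\leq j,l\leq n-1$ put
\[
t=s_3^n(s_1s_3^{-1})^j\cdot s_4^n(s_2s_4^{-1})^l,\qquad T=tT_0.
\]
Then $\chi(t)=2n\mu$ and $T\cap G_\xi=\{t\}$. In particular, these $(n-1)^2$ cosets are distinct.

The product of the paths $U$ and $U'$ is an embedded rectangular grid of squares with $t$ as an interior vertex. The loop $\gamma$ differs from the boundary of this grid by four loops. They lie in the cosets
\[
\langle s_1,s_2,s_3\rangle,\qquad U'\langle s_1,s_2,s_3\rangle,\qquad\langle s_1,s_2,s_4\rangle,\qquad U\langle s_1,s_2,s_4\rangle,
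\]
and can be filled by squares there. None of these cosets contains $t$. By Claim \ref{claimSquare}, $\mathrm{hol}_T(\gamma)$ is therefore conjugate to the holonomy around the union of the four squares of the grid at $t$.

The neighbours of $t$ in the grid are $ts_1,ts_2,ts_3,ts_4$. So along the boundary of this union the vertex $u(h)$ travels once around $\xi$, and $\mathrm{hol}_T(\gamma)$ is conjugate to $x^{\pm1}\in\Pi_t$. By Proposition \ref{propPi}(a), \eqref{eqF3} and Lemma \ref{lemSigma},
\[
\nu_T(\mathrm{hol}_T(\gamma))=\nu_{2n\mu}(x)=F_\sigma(2^{k+1})\geq P_k(\sigma)\simeq f(n)/n^2.
\]
Summing over $j$ and $l$ gives $\|\gamma\|\gtrsim f(n)$, and \eqref{eqNormArea} completes the proof.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thmMain}]
By Proposition \ref{propUpper}, the group $N$ is finitely presented and $\delta_N\preccurlyeq f$. By Proposition \ref{propLower}, we have $\delta_N(16n)\gtrsim f(n)$ when $n$ is a power of $2$. Together with hypothesis (1), this gives $f\preccurlyeq\delta_N$.
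\end{proof}

\begin{proof}[Proof of Corollary \ref{corPowers}]
Let $f(n)=n^\alpha(\log(n+1))^\theta$. Take $d=\alpha-1$ if $\alpha$ is an integer and $\theta<0$, and $d=\lfloor\alpha\rfloor$ otherwise. Then hypotheses (1) and (2) hold. Computing $k\alpha$ up to a bounded error requires only $\lceil\log_2k\rceil$ digits of $\alpha$, so (3) holds too.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{corSpectrum} and \ref{corOsc}]
A finitely presented subgroup of a right-angled Artin group has solvable word problem, and hence a computable Dehn function. If its Dehn exponent exists, it is therefore the limit of a computable sequence of rationals.

For the converse, integers $\alpha\geq5$ are covered by Corollary \ref{corPowers}. For $\alpha=4$ take a Bestvina--Brady group with quartic Dehn function \cite{ABDDY,CGM}, and multiply the ambient group by $\ZZ$ to make the quotient $\ZZ^2$.

Now let $d\geq4$ be an integer and $\eta>0$. Let $(\alpha_j)$ be a sequence of rationals in $[\max(d,4+\eta),\,d+1]$ such that $\alpha_j$ is computable in time polynomial in $j$. Define
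\[
f(n)=2^{\alpha_1+\dots+\alpha_k}\qquad\text{for }2^k\leq n<2^{k+1}.
\]
This function satisfies the hypotheses of Theorem \ref{thmMain}.

Suppose that $\alpha>4$ is not an integer and is the limit of a computable sequence of rationals. Put $d=\lfloor\alpha\rfloor$ and choose $\eta<\alpha-4$. Discard finitely many terms of the sequence, so that the others lie in the required interval. Let $\alpha_j$ be the last remaining term produced within $j$ steps of computation, or the first remaining term if none has been produced yet. Then $\log f(n)/\log n\to\alpha$, which proves Corollary \ref{corSpectrum}.

For Corollary \ref{corOsc}, let $\alpha_j$ take the values $d$ and $d+1$ alternately on the intervals $l!\leq j<(l+1)!$.
\end{proof}

\begin{remark}
The three terms in the upper bound explain the shape of Theorem \ref{thmMain}. The term $n^4$ is the cost of pushing a filling into $N$, as for Bestvina--Brady groups. The term $n^d$ comes from the $O(n)$ faces at which arbitrary generators of $\Pi$ can occur, including those introduced by the Higman embedding. The loop $\xi$ is no more expensive than these generators, but it can occur $n^2$ times, and this is why it determines the Dehn function. Reaching exponents below $4$ by this method would require a more economical way of pushing fillings.
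\end{remark}

\end{document}
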